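# A consistent positive answer to the Scarborough–Stone problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scarborough and Stone asked in 1966 whether every product of sequentially compact spaces is countably compact. For regular spaces, consistent counterexamples have been known since the 1970s. We prove that a positive answer is also consistent, relative to a measurable cardinal $\lambda$ with $2^\lambda=\lambda^{++}$. Relative to that hypothesis, the problem is therefore independent of ZFC.

## 1. Introduction

Scarborough and Stone [16] proved that a product of at most $\aleph_1$ sequentially compact spaces is countably compact. They asked whether this holds for all products. The best previous results are as follows.

- Nyikos and Vaughan [14] gave a counterexample in ZFC with Hausdorff, non-regular factors. The problem has since been understood to concern regular (or Tychonoff) spaces.
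- Tychonoff counterexamples exist under $\diamondsuit$ (Vaughan [17]), CH (Rajagopalan; see also [15]), $\mathfrak b=\mathfrak c$ (van Douwen [4]) and $\diamondsuit(\mathfrak s)$ (Gaspar-Arreola, Hernández-Hernández and Hrušák [9]). They also exist in a model of Dow [5].
- Under PFA the answer is positive for hereditarily normal factors (Nyikos, Soukup and Veličković [13]).

The consistency of a positive answer for all regular spaces is recorded as open by Dow [5] and by Corral, Dow and Szeptycki [2]. We prove it.

Let $\mathcal U$ be a free ultrafilter on $\omega$. A point $x\in X$ is a *$\mathcal U$-limit* of $f:\omega\to X$ if $f^{-1}[O]\in\mathcal U$ for every neighbourhood $O$ of $x$. The space $X$ is *$\mathcal U$-compact* if every such $f$ has a $\mathcal U$-limit.

**Theorem 1.** Suppose that ZFC is consistent with the existence of a measurable cardinal $\lambda$ such that $2^\lambda=\lambda^{++}$. Then ZFC is consistent with the following statement:

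> There is a free ultrafilter $\mathcal U$ on $\omega$ such that every regular sequentially compact space is $\mathcal U$-compact. Consequently, every product of regular sequentially compact spaces is countably compact.

The last sentence follows because $\mathcal U$-limits are cluster points and can be taken coordinatewise. Together with the known counterexamples, the theorem makes the Scarborough–Stone problem independent of ZFC, for regular and for Tychonoff spaces. The hypothesis is consistent relative to a cardinal $\lambda$ of Mitchell order $\lambda^{++}$ (Gitik [10]). We do not determine whether large cardinals are necessary.

**Method.** Part of the argument resembles Brendle's construction of base matrices [1], which combines two steps. First, the absence of long chains in $\mathcal P(\omega)$ bounds the height of the construction by a cardinal below $\mathfrak c$. Second, his Crucial Lemma shows that a family of fewer than $\mathfrak c$ sets is not maximal, by exhibiting a tree with more branches than the family can catch.

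Here Lemma 6 plays the first role: it reduces convergence along $\mathcal U$ to $\lambda^+<\mathfrak c$ requirements. Lemma 4 is the branch count. Each requirement will exclude countably many candidates, which could fill an entire binary tree. We therefore use the tree $\lambda^{<\omega}$, for a singular $\lambda$ with $\lambda^{\aleph_0}>\lambda^+$. The main new work is to construct an ultrafilter for which each requirement does exclude only countably many candidates.

We use several known ideas. The forcing is an iteration with restricted memory, a technique of Shelah. Section 6 adapts arguments about the weak Freese–Nation property [7, 8]. Hypothesis (H3) below is a variant of very weak square [6]. Ordering the commitments for an ultrafilter by height is suggested by work of Kunen, van Mill and Mills [12].

## 2. The ground model

Assume that the ground model $V$ satisfies the following.

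**(H1)** $\lambda$ is an uncountable strong limit cardinal of cofinality $\omega$, and $\kappa:=\lambda^{++}=2^\lambda$. Hence $\lambda^{\aleph_0}=\kappa^\lambda=\kappa$.

**(H2)** $\square_{\lambda^+}$ holds. That is, there are clubs $C_\gamma\subseteq\gamma$, for limit $\gamma<\kappa$, of order type at most $\lambda^+$, such that $C_\beta=C_\gamma\cap\beta$ whenever $\beta$ is a limit point of $C_\gamma$.

**(H3)** There is a family $\mathcal S\subseteq[\kappa]^{\le\aleph_0}$ such that:

- **(S1)** every subset of $\kappa$ of size at most $\lambda$ includes at most $\lambda$ members of $\mathcal S$;
- **(S2)** every subset of $\kappa$ of size at most $\aleph_1$ is a countable union of sets $b$ with $[b]^{\le\aleph_0}\subseteq\mathcal S$.

**Lemma 2.** (H1)–(H3) are consistent under the hypothesis of Theorem 1.

*Proof.* Start with $\lambda$ measurable and $2^\lambda=\lambda^{++}$. Add a $\square_{\lambda^+}$-sequence by initial segments. This adds no $\lambda^+$-sequences of ordinals [3], so both assumptions remain true. Call the resulting model $V_0$.

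Let $V$ be a Prikry extension of $V_0$ at $\lambda$. Prikry forcing has size $2^\lambda$, is $\lambda^+$-cc, preserves cardinals and adds no bounded subsets of $\lambda$ [11]. Thus (H1) and (H2) hold. Let $\mathcal S=([\kappa]^{\le\aleph_0})^{V_0}$. Every set of at most $\lambda$ ordinals is covered by a set of size $\lambda$ in $V_0$. Since $\lambda^{\aleph_0}=\lambda$ in $V_0$, (S1) follows.

For (S2), use the strong Prikry property: for every dense open set $D$, every condition has a direct extension all of whose extensions with sufficiently long stems lie in $D$. Let $\dot h$ name a function $\omega_1\to\kappa$. By completeness of the measure and genericity, some $(s,A)$ in the generic filter has this property for all the dense sets deciding $\dot h(i)$, $i<\omega_1$.

Let $r_m$ be the condition whose stem consists of the first $|s|+m$ Prikry points and whose measure-one set is the part of $A$ above that stem. Each $r_m$ is in the generic filter, and each $\dot h(i)$ is decided by some $r_m$. So the range of $h$ is the union of the sets
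$$b_m=\{\alpha:\exists i<\omega_1\ (r_m\Vdash\dot h(i)=\alpha)\}\in V_0 .$$
As $|b_m|\le\aleph_1$, all subsets of $b_m$ lie in $V_0$. ∎

## 3. The forcing

Work in $V$. Let $P$ be the set of finite partial functions $p$ from $\kappa$ to $2^{<\omega}\times[\lambda]^{<\omega}$. Write $p(\beta)=(s^p_\beta,F^p_\beta)$, and call $s^p_\beta$ the *stem* at $\beta$. For $a\subseteq\kappa$, let $P_a=\{p\in P:\operatorname{dom}p\subseteq a\}$.

A *name* means a countable set $\dot X\subseteq\omega\times P$ in $V$. Its interpretation is
$$\dot X^G=\{k:\exists p\in G\ (k,p)\in\dot X\}.$$
It is an *$a$-name* if $\dot X\subseteq\omega\times P_a$. A family of subsets of $\omega$ is *centered* if all its finite intersections are infinite.

List in type $\kappa$, each $\kappa$ times, all pairs consisting of a set $a\in[\kappa]^{\le\lambda}$ and a $\lambda$-sequence of $a$-names. By recursion on $\beta<\kappa$ we define the order on $P_\beta$, a set $a_\beta\subseteq\beta$, and $a_\beta$-names $\dot X_{\beta,j}$ for $j<\lambda$. Call a set $a$ a *support* if $a_\gamma\subseteq a$ for all $\gamma\in a$.

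Put $q\le p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and, for every $\gamma\in\operatorname{dom}p$:

- $s^q_\gamma\supseteq s^p_\gamma$ and $F^q_\gamma\supseteq F^p_\gamma$;
- if $j\in F^p_\gamma$, $k\ge|s^p_\gamma|$ and $s^q_\gamma(k)=1$, then $q{\restriction}a_\gamma$ forces $k\in\dot X_{\gamma,j}$ in $P_{a_\gamma}$.

Suppose the $\beta$th pair consists of a support $a\subseteq\beta$ and names that $P_a$ forces to be centered. Then take these as $a_\beta$ and $(\dot X_{\beta,j})_{j<\lambda}$. Otherwise let $a_\beta=\emptyset$ and let every $\dot X_{\beta,j}$ name $\omega$.

Restriction to a support preserves $\le$, and transitivity follows by induction. Ordinals and unions of supports are supports. Every set of size at most $\lambda$ is included in a support of size at most $\lambda$. The next two facts follow directly from the definition of the order.

**(F1)** If $a$ is a support, $r\in P_a$ and $r\le p{\restriction}a$, then $r\cup p{\restriction}(\kappa\setminus a)$ extends both $r$ and $p$. Hence $P_a$ is a complete suborder of $P$.

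**(F2)** Finitely many conditions whose stems agree on common coordinates have a greatest lower bound. It is obtained by taking the union of the domains and, at each $\beta$, the union of the sets $F_\beta$. In particular, if $\operatorname{dom}p\subseteq R_0\cup\dots\cup R_{r-1}$, then $p$ is the greatest lower bound of the conditions $p{\restriction}R_l$.

By (F2) and the $\Delta$-system lemma, $P$ is ccc. Let $G$ be $P$-generic over $V$. **From now on we work in $V[G]$.** We often use ccc covering: if $Z\in V$ and $\mu$ is infinite, every subset of $Z$ of size at most $\mu$ is included in a subset of $Z$ of size at most $\mu$ that lies in $V$.

**Lemma 3.** We have $\mathfrak c\le\kappa$. Every centered family of size at most $\lambda$ has an infinite pseudo-intersection.

*Proof.* There are $\kappa$ names, and every subset of $\omega$ has one.

Given a centered $\lambda$-sequence, choose in $V$ a sequence of names for it that is forced to be centered. These are $a$-names for some support $a$ of size at most $\lambda$, so they are used at some stage $\beta$. Put
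$$Y=\{k:\exists p\in G\ s^p_\beta(k)=1\}.$$
For each $j$, it is dense to have $j\in F^p_\beta$. Hence $Y\subseteq^*\dot X^G_{\beta,j}$.

Given $p$ with $\beta\in\operatorname{dom}p$, we can extend $p{\restriction}a_\beta$ in $P_{a_\beta}$ to force some $k\ge|s^p_\beta|$ into $\bigcap_{j\in F^p_\beta}\dot X_{\beta,j}$. Apply (F1), and then extend the stem at $\beta$ by zeros followed by a $1$ at $k$. By density, $Y$ is infinite. ∎

## 4. Counting branches

**Lemma 4.** Let $|S|\ge\lambda$, and let $\mathcal E$ be a family of at most $\lambda^+$ countable subsets of $S$. Then some countably infinite $u\subseteq S$ has finite intersection with every member of $\mathcal E$.

*Proof.* We may assume that $S=\lambda^{<\omega}$. By ccc covering, we may also assume that each $E\in\mathcal E$ lies in $V$.

For $h\in({}^\omega\lambda)^V$ put $u_h=\{h{\restriction}n:n<\omega\}$. If $u_h\cap E$ is infinite, then this intersection, which lies in $V$, determines $h$. So each $E$ has infinite intersection with at most $(2^{\aleph_0})^V<\lambda$ of the sets $u_h$. Altogether at most $\lambda^+$ of the $\lambda^{++}$ branches are excluded. ∎

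## 5. Elementary submodels

Let $\Omega\in V$ be the set of finite tuples whose entries are ordinals below $\kappa$, conditions or names. In $V$, fix a bijection $\varphi:\kappa\to\Omega$ and use it to regard $\mathcal S$ as a family of subsets of $\Omega$. Thus (S1) and (S2) apply to subsets of $\Omega$ that lie in $V$. Also fix in $V$ surjections $e_\alpha:\lambda^+\to\alpha$ for $0<\alpha<\kappa$.

Take a large regular $\chi$ and a well-order $\lhd$ of $H(\chi)$. A *submodel* is an elementary substructure $N$ of $(H(\chi),\in,\lhd)$ that includes $\lambda$ and has the following as elements: $\lambda$, $(P,\le)$, $G$, the set of names, $\varphi$, $\mathcal S$, and the sequences $(a_\beta)$, $(C_\gamma)$, $(e_\alpha)$.

Every element of $N$ of size at most $\lambda$ is a subset of $N$. Hence the *height* $\operatorname{ht}N=N\cap\lambda^+$ is an ordinal, $N\cap\kappa$ is a support, and
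$$N\cap\alpha=e_\alpha[\operatorname{ht}N]\qquad(0<\alpha\in N\cap\kappa).\tag{1}$$
Every subset of $\omega$ in $N$ has a name in $N$, and every name in $N$ is an $(N\cap\kappa)$-name. We also have:

**(M)** If $\operatorname{ht}N$ and $\sup(N\cap\kappa)$ have uncountable cofinality, then every $c\in\mathcal S$ with $c\subseteq N$ belongs to $N$.

Indeed, (1) gives $c\subseteq\varphi[e_\alpha[i]]$ for some $\alpha\in N\cap\kappa$ and $i<\operatorname{ht}N$. By (S1), the members of $\mathcal S$ included in this set form an element of $N$ of size at most $\lambda$.

We use the following terms.

- A *model* is a submodel of size $\lambda$.
- A model $N$ is *good* if $\operatorname{cf}(\operatorname{ht}N)>\omega$ and, for $\gamma=\sup(N\cap\kappa)$, we have $C_\gamma\subseteq N$ and $\operatorname{otp}C_\gamma=\operatorname{ht}N$.
- A *filtration* is a continuous $\in$-chain $(N_\eta)_{\eta<\lambda^+}$ of models.
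- A submodel $K$ is *wide* if $K\cap\kappa$ is an ordinal of cofinality $\lambda^+$.

The union of a filtration is wide. Property (M) applies to good models and to wide submodels.

**Lemma 5.**

(a) For every filtration there is a club $E\subseteq\lambda^+$ such that $N_\eta$ is good whenever $\eta\in E$ has uncountable cofinality. In particular, every subset of $\omega$ belongs to a good model.

(b) If $N$ is good, then $N\cap\kappa$ and $N\cap\Omega$ lie in $V$.

(c) If $M,N$ are good and $\operatorname{ht}M<\operatorname{ht}N$, then $M\cap N\cap\mathcal P(\omega)$ is included in an element of $N$ of size at most $\lambda$.

*Proof.* (a) Let $\alpha=\kappa\cap\bigcup_\eta N_\eta$, and enumerate $C_\alpha$ increasingly as $(\gamma_\eta)_{\eta<\lambda^+}$. For club many limit $\eta$,
$$\operatorname{ht}N_\eta=\eta,\qquad \sup(N_\eta\cap\kappa)=\gamma_\eta,\qquad \{\gamma_\zeta:\zeta<\eta\}\subseteq N_\eta .$$
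By coherence, the last set is $C_{\gamma_\eta}$.

For (b) and (c), let $N$ be good of height $\delta$. Let $\gamma<\kappa$ be a limit ordinal in which $N\cap\gamma$ is cofinal. We claim that
$$C_\gamma\subseteq N,\qquad \operatorname{otp}C_\gamma<\delta\ \text{ if }\gamma\in N,\qquad \operatorname{otp}C_\gamma=\delta\ \text{ if }\gamma\notin N.\tag{2}$$
If $\gamma\in N$, then $\operatorname{cf}\gamma\le\lambda$ gives $|C_\gamma|\le\lambda$, and (2) follows. If $\gamma=\sup(N\cap\kappa)$, then (2) holds by goodness.

In the remaining case let $\gamma^*=\min((N\cap\kappa)\setminus\gamma)>\gamma$. This is a limit ordinal in which $N\cap\gamma^*$ is bounded, so it has cofinality $\lambda^+$. By elementarity, $N\cap C_{\gamma^*}$ consists of the first $\delta$ elements of $C_{\gamma^*}$ and is cofinal in $\gamma$. By coherence it equals $C_\gamma$. This proves (2).

By (1) and (2),
$$N\cap\gamma=\bigcup\{e_\alpha[\delta]:0<\alpha\in C_\gamma\}.\tag{3}$$
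Taking $\gamma=\sup(N\cap\kappa)$ proves (b), since $N\cap\Omega=\varphi[N\cap\kappa]$.

For (c), let $\gamma=\sup(M\cap N\cap\kappa)$. By (2) for $M$, we have $\operatorname{otp}C_\gamma\le\operatorname{ht}M<\operatorname{ht}N$. By (2) for $N$, it follows that $\gamma\in N$. Since also $\operatorname{ht}M\in N$, formula (3) for $M$ gives $M\cap\gamma\in N$. This set includes $M\cap N\cap\kappa$. Its preimage under the $\lhd$-least injection $\mathcal P(\omega)\to\kappa$ is as required. ∎

## 6. Interpolation

**Lemma 6.** Let $K$ be wide and let $X\subseteq\omega$. The ideal
$$J=\{Y\in K\cap\mathcal P(\omega):Y\cap X=\emptyset\}$$
has a $\subseteq$-cofinal subset of size at most $\lambda$.

*Proof.* Let $\alpha=K\cap\kappa$. The sets $\Omega_\xi=\varphi[e_\alpha[\xi]]$, for $\xi<\lambda^+$, lie in $V$ and have size at most $\lambda$. They increase continuously to $K\cap\Omega\in V$. Fix an $a$-name $\dot X$ for $X$, where $a$ is a support of size at most $\lambda$.

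For $q\in G\cap P_a$, let $Z_q\in V$ be the set of pairs $(\dot Y,r)\in K$, consisting of a name and a condition, such that every common extension of $q$ and $r$ forces $\dot Y\cap\dot X=\emptyset$. For $c\subseteq Z_q$ put
$$Y_c=\bigcup\{\dot Y^G:(\dot Y,r)\in c,\ r\in G\}.$$
This set is disjoint from $X$. If $c\in\mathcal S$, then $Y_c\in J$ by (M).

Every $Y\in J$ has the form $Y_{\{z\}}$ for some $q\in G\cap P_a$ and $z\in Z_q$. To see this, take a name $\dot Y\in K$ for $Y$. By (F1), some $p\in G\cap P_{a\cup\alpha}$ forces $\dot Y\cap\dot X=\emptyset$. By (F2), $q=p{\restriction}a$ and $z=(\dot Y,p{\restriction}\alpha)$ work.

Since $|P_a|\le\lambda$, by (S1) it suffices to prove the following for each $q$:

> There is $\xi<\lambda^+$ such that, for every $z\in Z_q$, some $c\in\mathcal S$ with $c\subseteq Z_q\cap\Omega_\xi$ satisfies $Y_{\{z\}}\subseteq Y_c$.

Suppose not. Choose increasing ordinals $\xi_i$ and elements $z_i\in Z_q\cap\Omega_{\xi_{i+1}}$, for $i<\omega_1$, such that $z_i$ witnesses the failure for $\xi_i$. Let $\delta=\sup_i\xi_i$.

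By ccc covering and (S2), there is $b\in V$ with $b\subseteq Z_q\cap\Omega_\delta$ such that $z_i\in b$ for uncountably many $i$, and every countable subset of $b$ in $V$ belongs to $\mathcal S$. Since $Y_b\subseteq\omega$, some countable $c\subseteq b$ satisfies $Y_c=Y_b$. By ccc covering we may take $c\in V$, so that $c\in\mathcal S$.

For sufficiently large $i$ with $z_i\in b$, we have $c\subseteq\Omega_{\xi_i}$ and $Y_{\{z_i\}}\subseteq Y_c$. This contradicts the choice of $z_i$. ∎

**Lemma 7.** Let $N,N',M_0,\dots,M_{r-1}$ be models such that $M_j\cap N\cap\mathcal P(\omega)\subseteq N'$ for all $j<r$. Let $Y\in N$ and $X_j\in M_j$ be subsets of $\omega$ with $Y\cap\bigcap_{j<r}X_j=\emptyset$. Then there is $Y'\in N'$ with $Y\subseteq Y'\subseteq\omega$ and $Y'\cap\bigcap_{j<r}X_j=\emptyset$.

*Proof.* There is an increasing continuous chain $(B_\alpha)_{\alpha<\kappa}$ of subalgebras of $\mathcal P(\omega)$, each of size at most $\lambda^+$, with $B_0=\{\emptyset,\omega\}$ and union $\mathcal P(\omega)$, such that:

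$(*)$ For all $\alpha<\kappa$ and $X\subseteq\omega$, the ideal $\{Z\in B_\alpha:Z\cap X=\emptyset\}$ has a cofinal subset of size at most $\lambda$.

To obtain it, take a continuous $\in$-chain $(K_\alpha)_{0<\alpha<\kappa}$ of submodels of size $\lambda^+$ that covers $\mathcal P(\omega)$ and whose successor terms are wide. Put $B_\alpha=K_\alpha\cap\mathcal P(\omega)$. Lemma 6 gives $(*)$ at successors and at limits of cofinality $\lambda^+$. At other limits, take a union of at most $\lambda$ earlier cofinal sets.

Use the $\lhd$-least chain $(B_\alpha)$ with these properties. It belongs to every model. The *rank* of $X$ is the least $\alpha$ with $X\in B_\alpha$. It is zero or a successor. For models $M,M'$ we have two facts.

1. If $\alpha\in M\cap M'$ and $\operatorname{ht}M\le\operatorname{ht}M'$, then $M\cap B_\alpha\subseteq M'$. This follows by considering the $\lhd$-least surjection $\lambda^+\to B_\alpha$.
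2. If $X,\alpha\in M$ and $Z\in B_\alpha$ is disjoint from $X$, then $X$ has a superset in $M\cap B_\alpha$ that is disjoint from $Z$. Indeed, $M$ includes a cofinal set as in $(*)$, and we take the complement of a member that includes $Z$.

We argue by induction on $r$ and, for fixed $r$, on the maximum rank $\rho$ of the entries $Y,X_0,\dots,X_{r-1}$. If $r=0$ or $\rho=0$, then $Y\in\{\emptyset,\omega\}$ and we take $Y'=Y$. Otherwise write $\rho=\alpha+1$. A model containing an entry of rank $\rho$ contains $\rho$ and $\alpha$.

*Case 1: exactly one entry has rank $\rho$.* The intersection of the other entries lies in $B_\alpha$. By fact 2, we can replace that entry by a superset in $B_\alpha$ from its own model, keeping the total intersection empty. The maximum rank decreases.

*Case 2: $X_i$ and $X_j$ have rank $\rho$, with $i\ne j$.* Say $\operatorname{ht}M_i\le\operatorname{ht}M_j$. By fact 1, $X_i\in M_j$. Replace the two entries by $X_i\cap X_j\in M_j$. This decreases $r$.

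*Case 3: $Y$ and some $X_j$ have rank $\rho$.* If $\operatorname{ht}N\le\operatorname{ht}M_j$, then $Y\in M_j\cap N$ by fact 1. So $Y\in N'$, and $Y'=Y$ works. Otherwise $X_j\in M_j\cap N$, so $X_j\in N'$. Apply the induction hypothesis to $Y\cap X_j\in N$ and the other $r-1$ sets, obtaining $Y''\in N'$. Then $Y'=Y''\cup(\omega\setminus X_j)$ works. ∎

Through a definable pairing function, Lemma 7 applies equally to subsets of $\omega\times\omega$.

## 7. Tame sets

A *ladder of height $\delta$* is an $\in$-chain $(N_\xi)_{\xi<\omega_1}$ of good models whose union is a good model of height $\delta$. No continuity is required. An uncountable subsequence of a ladder is a ladder with the same union.

For $\delta<\lambda^+$, let $\mathcal L_\delta$ be the union of all good models of height less than $\delta$. The union of any ladder of height at most $\delta$ is included in $\mathcal L_\delta$.

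Let $\pi:\omega\times\omega\to\omega$ be the first projection. Call $T\subseteq\omega$ *$\delta$-tame* if
$$T=\pi[X_0\cap\dots\cap X_{r-1}]$$
for some subsets $X_j\in\mathcal L_\delta$ of $\omega\times\omega$. We allow $r=0$, which gives $T=\omega$. Every subset of $\omega$ in $\mathcal L_\delta$ is $\delta$-tame. The $\delta$-tame sets are closed under finite intersections, since two witnesses in the second coordinate can be coded by one.

**Lemma 8.** Let $(N_\xi)_{\xi<\omega_1}$ be a ladder of height $\delta$ with union $N$, and let $T$ be $\delta$-tame. There is $\xi<\omega_1$ such that every $A\in N\cap\mathcal P(\omega)$ disjoint from $T$ is included in some $D\in N_\xi\cap\mathcal P(\omega)$ disjoint from $T$.

*Proof.* Write $T=\pi[\bigcap_jX_j]$, where $X_j\in M_j$ and each $M_j$ is good of height less than $\delta$. By Lemma 5(c), a single $N_\xi$ includes all the sets $M_j\cap N\cap\mathcal P(\omega)$.

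Given $A$, apply Lemma 7 to $Y=A\times\omega$ and $N'=N_\xi$. For the resulting $Y'$, put $D=\{k:\{k\}\times\omega\subseteq Y'\}$. ∎

The next lemma replaces arbitrary sets with empty intersection by tame ones.

**Lemma 9.** Let $M_0,\dots,M_{r-1}$ be good models included in $\mathcal L_\delta$. Let $W_0,\dots,W_{r-1}\subseteq\omega$ have empty intersection. Suppose that $A^j_\xi\in M_j$ and $A^j_\xi\subseteq W_j$ for all $j<r$ and $\xi<\omega_1$.

Then there are $\delta$-tame sets $W'_0,\dots,W'_{r-1}$ with empty intersection such that, for uncountably many $\xi$, we have $A^j_\xi\subseteq W'_j$ for all $j<r$.

*Proof.* Put $R_j=M_j\cap\kappa$ and $R=\bigcup_jR_j$. By Lemma 5(b), these supports lie in $V$. Choose names $\dot W_j$ for the sets $W_j$ whose intersection is forced to be empty.

Let $Z\in V$ be the set of tuples $(\dot B^0,\dots,\dot B^{r-1},p)$ such that, for every $j$, $\dot B^j$ is a name in $M_j$ and $p\Vdash\dot B^j\subseteq\dot W_j$. For each $\xi$, some tuple in $Z$ has $p\in G$ and $(\dot B^j)^G=A^j_\xi$ for all $j$. By ccc covering, there is a sequence in $V$
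$$(\dot B^0_i,\dots,\dot B^{r-1}_i,p_i)\qquad(i<\omega_1)$$
of members of $Z$ that lists such a tuple for every $\xi$, say at index $i(\xi)$.

In $V$, partition $\omega_1$ into countably many sets $I$ with the following properties.

(i) The stems of the conditions $p_i$, $i\in I$, agree on common coordinates.

(ii) For every countable $c\subseteq I$ in $V$ and every $j<r$, the set
$$b_j(c)=\{(i,\dot B^j_i,p_i{\restriction}R_j):i\in c\}$$
belongs to $\mathcal S$.

For (i), let $d=\bigcup_i\operatorname{dom}p_i$. Since $|d|\le\aleph_1$, the product $(2^{<\omega})^d$ of countable discrete spaces is separable. Assign to each $p_i$ a member of a countable dense set that extends its function of stems. For (ii), apply (S2) to each of the sets $b_j(\omega_1)$. Then take a common refinement of these finitely many partitions.

Fix a piece $I$ containing $i(\xi)$ for uncountably many $\xi$. Define
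$$W'_j=\bigcup\{(\dot B^j_i)^G:i\in I,\ p_i{\restriction}R\in G\}.\tag{4}$$
If $i(\xi)\in I$, then $A^j_\xi\subseteq W'_j$ for all $j$.

*The intersection is empty.* Suppose $k\in\bigcap_jW'_j$, with witnesses $i_j\in I$. The $\dot B^j_{i_j}$ are $R$-names. Hence some $q\in G\cap P_R$ extends every $p_{i_j}{\restriction}R$ and forces $k\in\dot B^j_{i_j}$ for every $j$.

By (i) and (F2), the conditions $p_{i_j}$ have a greatest lower bound $p$, and $q\le p{\restriction}R$. By (F1), $q$ and $p$ have a common extension. That extension forces $k\in\bigcap_j\dot W_j$, a contradiction.

*The sets are tame.* Some nonempty countable $c\subseteq I$ already gives all the unions in (4). By ccc covering we may take $c\in V$. For each $j$ we have $b_j(c)\subseteq M_j$, so $b_j(c)\in M_j$ by (ii) and (M). In particular, $c$ and its $\lhd$-least enumeration $(t_n)_{n<\omega}$, repetitions allowed, belong to every $M_j$. Thus $M_j$ contains the sets
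$$X_j=\{(k,n):p_{t_n}{\restriction}R_j\in G\},\qquad X'_j=\{(k,n):k\in(\dot B^j_{t_n})^G\}.$$
By (F2), $W'_j=\pi[X'_j\cap X_0\cap\dots\cap X_{r-1}]$. This set is $\delta$-tame. ∎

## 8. The ultrafilter

**Proposition 10.** There is a free ultrafilter $\mathcal U$ on $\omega$ with the following property. Suppose that $(N_\xi)_{\xi<\omega_1}$ is a ladder with union $N$ and that, for each $\xi$, the set $A_\xi\in N\cap\mathcal P(\omega)$ meets every member of $\mathcal U\cap N_\xi$. Then $\bigcup_\xi A_\xi\in\mathcal U$.

*Proof.* We construct increasing proper filters $\mathcal F_\delta$ for $\delta<\lambda^+$. Let $\mathcal F_{<\delta}$ be the union of the earlier filters and the cofinite filter.

Call $W\subseteq\omega$ *$\delta$-large* if there are a ladder $(N_\xi)$ of height $\delta$, with union $N$, and sets $A_\xi\in N$ such that $A_\xi\subseteq W$ and $A_\xi$ meets every member of $\mathcal F_{<\delta}\cap N_\xi$. In this situation, any subset of $\omega$ that includes $A_\xi$ for uncountably many $\xi$ is also $\delta$-large.

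We maintain two conditions:

- $\mathcal F_{<\delta}$ contains $X$ or $\omega\setminus X$ for every $X\in\mathcal L_\delta\cap\mathcal P(\omega)$.
- $\mathcal F_{<\delta}$ is generated by the cofinite sets, some members of $\mathcal L_\delta$, and all $\varepsilon$-large sets for $\varepsilon<\delta$.

**Claim.** $\mathcal F_{<\delta}$ and the $\delta$-large sets together generate a proper filter.

Suppose not. Then there are sets $W_0,\dots,W_{r-1}$ with empty intersection, each of which is $\delta$-large or one of the listed generators. At least one is $\delta$-large. So there is a good model of height less than $\delta$, and the cofinite sets belong to $\mathcal L_\delta$.

We apply Lemma 9. If $W_j$ is $\varepsilon$-large for some $\varepsilon\le\delta$, use its witnessing sets and the union of its witnessing ladder. Otherwise use the constant sequence $W_j$ and a good model of height less than $\delta$ that contains it. We obtain $\delta$-tame sets $W'_0,\dots,W'_{r-1}$ with empty intersection, each of which belongs to $\mathcal F_{<\delta}$ or is $\delta$-large.

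Among finite lists with these properties, choose one with the fewest entries outside $\mathcal F_{<\delta}$. As $\mathcal F_{<\delta}$ is proper, there is such an entry, say $W'_0$. Let $(N_\xi)$ and $(A_\xi)$ witness that it is $\delta$-large.

The set $T=\bigcap_{j>0}W'_j$ is $\delta$-tame and disjoint from every $A_\xi$. Take $\xi$ as in Lemma 8. Then some $D\in N_\xi$ satisfies
$$A_\xi\subseteq D\subseteq\omega\setminus T.$$
Since $A_\xi$ meets every member of $\mathcal F_{<\delta}\cap N_\xi$, we have $\omega\setminus D\notin\mathcal F_{<\delta}$. But $D\in\mathcal L_\delta$, so $D\in\mathcal F_{<\delta}$ and $D$ is $\delta$-tame. Replacing $W'_0$ by $D$ contradicts minimality. This proves the Claim.

Extend the filter of the Claim to an ultrafilter. Let $\mathcal F_\delta$ be generated by $\mathcal F_{<\delta}$, the $\delta$-large sets, and the members of this ultrafilter that lie in $\mathcal L_{\delta+1}$. The two conditions are preserved, and they pass to limits.

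Let $\mathcal U=\bigcup_{\delta<\lambda^+}\mathcal F_\delta$. By Lemma 5(a), this is a free ultrafilter. For a ladder of height $\delta$ we have $\mathcal U\cap N_\xi=\mathcal F_{<\delta}\cap N_\xi$. So the union in the statement is $\delta$-large and belongs to $\mathcal U$. ∎

## 9. Proof of Theorem 1

By Lemma 2, it suffices to show that the ultrafilter $\mathcal U$ of Proposition 10 works in $V[G]$. Let $X$ be regular and sequentially compact, and let $f:\omega\to X$. Put
$$\mathcal A=\{Y\in[\omega]^{\aleph_0}:f{\restriction}Y\text{ converges}\}.$$
Every infinite subset of $\omega$ includes a member of $\mathcal A$.

Take a filtration $(N_\eta)_{\eta<\lambda^+}$ with $\mathcal U,\mathcal A\in N_0$, and let $K$ be its union. Let $E$ be a club as in Lemma 5(a), and put $S=\{\eta\in E:\operatorname{cf}\eta>\omega\}$.

For each $\eta\in S$, Lemma 3 and elementarity give a pseudo-intersection
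$$Y_\eta\in\mathcal A\cap N_{\eta+1}$$
of $\mathcal U\cap N_\eta$. Let $y_\eta\in X$ be a limit of $f{\restriction}Y_\eta$. For $T\in\mathcal U$ define
$$E_T=\{\eta\in S:Y_\eta\cap T\text{ is finite}\}.$$
Then
$$y_\eta\in\overline{f[T]}\qquad\text{for all }\eta\in S\setminus E_T.\tag{5}$$

**Step 1: every $E_T$ is countable.** Otherwise there are $m<\omega$ and an increasing sequence $(\eta_\xi)_{\xi<\omega_1}$ in $S$ with $Y_{\eta_\xi}\cap T\subseteq m$ for all $\xi$. The supremum of this sequence lies in $S$, so $(N_{\eta_\xi})_{\xi<\omega_1}$ is a ladder.

The set $A_\xi=Y_{\eta_\xi}\setminus m$ belongs to the union of this ladder and meets every member of $\mathcal U\cap N_{\eta_\xi}$. By Proposition 10, $\bigcup_\xi A_\xi\in\mathcal U$. But this set is disjoint from $T\in\mathcal U$, a contradiction.

**Step 2: a candidate limit.** Since $|\mathcal U\cap K|\le\lambda^+$, Lemma 4 gives a countably infinite $u\subseteq S$ such that $u\cap E_T$ is finite for every $T\in\mathcal U\cap K$. Enumerate $u$ in type $\omega$ without repetitions, and let $x$ be a limit of a convergent subsequence of $(y_\eta)_{\eta\in u}$. By (5),
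$$x\in\overline{f[T]}\qquad\text{for all }T\in\mathcal U\cap K.\tag{6}$$

**Step 3: $x$ is a $\mathcal U$-limit of $f$.** Suppose that $O$ is an open neighbourhood of $x$ with $f^{-1}[O]\notin\mathcal U$. Then $T_0=\omega\setminus f^{-1}[O]\in\mathcal U$. By regularity, choose an open set $O'\ni x$ with $\overline{O'}\subseteq O$.

For $\eta\in S\setminus E_{T_0}$, (5) gives $y_\eta\notin O$, and hence $y_\eta\notin\overline{O'}$. So some cofinite subset of $Y_\eta$ is disjoint from $f^{-1}[O']$. This subset belongs to $K$. By Step 1 there are $\lambda^+$ such indices $\eta$.

Apply Lemma 6 to $K$ and $f^{-1}[O']$. Since the cofinal family it provides has size at most $\lambda$, a single set $Z\in K\cap\mathcal P(\omega)$ satisfies
$$Z\cap f^{-1}[O']=\emptyset,\qquad Y_\eta\subseteq^*Z\ \text{ for unboundedly many }\eta\in S.$$
Choose such an $\eta$ with $Z\in N_\eta$. As $Y_\eta$ is an infinite pseudo-intersection of $\mathcal U\cap N_\eta$, the set $\omega\setminus Z$ is not in $\mathcal U$. Hence $Z\in\mathcal U\cap K$, and (6) gives $x\in\overline{f[Z]}$. This is impossible, because the neighbourhood $O'$ of $x$ is disjoint from $f[Z]$.

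Thus every regular sequentially compact space in $V[G]$ is $\mathcal U$-compact. Every product of such spaces is therefore $\mathcal U$-compact, and so countably compact. ∎
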